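# The Space-Time Positive Mass Theorem with Arbitrary Ends

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Tilted Jang Graphs
3. Causal Killing Fields
4. Wave Fronts

References

## 1 Introduction

We prove the space-time positive mass theorem, and determine its equality case, for complete initial data sets of any dimension $n\ge3$ with one asymptotically flat end. There may be any number of further ends. Nothing is assumed there about the topology or about the growth of the curvature and the second fundamental form $h$. In the distinguished end we need only a decay which is optimal on the scale of powers.

The energy $E$ and the momentum $P$ are read off in a single end. One therefore expects that $E\ge|P|$ should not depend on the shape of remote parts of the space. For $h=0$ this is now a theorem [LUY], [LLU], [Z], [BW1]. For general $h$ it has been known only on spin manifolds.

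**Known Cases.** Suppose first that the space is compact outside one asymptotically flat end. After the work of Schoen and Yau [SY] and Witten [W], the inequality $E\ge|P|$ was obtained for $n\le7$ in [EHLS]. In all dimensions it is the main theorem of Lohkamp [L]. Proofs based on the dimension descent of Brendle and Wang [BW1] appeared in 2026 in [BW2], [HKLZ] and [T]. The recent Penrose inequality [O] sharpens the bound for one-ended exteriors with trapped boundary.

In the one-ended setting, $E=|P|$ characterizes slices of pp-waves. This is due to Hirsch and Zhang [HZ] for spin manifolds, and to Hirsch and Huang [HH] in general, building on Huang and Lee [HL1], [HL2].

With arbitrary ends, $E\ge|P|$ is known for spin manifolds [BaC], [CLZ]. Without spin, the closest result is Tsang's shielding theorem [T], Th. 1.2. It gives $E\ge0$ when $\operatorname{tr}h\le0$ in the shielding region and the energy condition holds with a definite margin on part of that region. We know of no earlier treatment of $E=|P|$ for arbitrary ends and general $h$, even on spin manifolds.

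**General Case.** We reduce the inequality to the one-ended positive *energy* theorem, using a Jang graph which is asymptotic to a tilted hyperplane. Neither a density theorem nor the boost theorem is needed. For the equality case we construct a causal Killing field and show that it is null near infinity. Its wave fronts turn out to be flat planes which fill the whole manifold, so that further ends cannot exist.

Ch. 1.1 contains the definitions, Ch. 1.2 the results and Ch. 1.3 the plan of the proofs.

### 1.1 Initial Data, Ends and Total Mass

Throughout,
$$q:=\tfrac{n-2}{2},\qquad c_n:=(n-1)\operatorname{Vol}(S^{n-1}).$$
We write $f=o_j(r^{-s})$ if $\partial^if=o(r^{-s-i})$ for $0\le i\le j$, and we use $O_j$ likewise.

**Definition 1.** *An **initial data set** $(M^n,g,h)$ is a connected smooth manifold without boundary, with a $C^2$ metric $g$ and a $C^1$ symmetric 2-tensor $h$. Let $S$ be the scalar curvature and $\pi:=h-(\operatorname{tr}h)g$. We set*
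$$\mu:=\tfrac12\big(S-|h|^2+(\operatorname{tr}h)^2\big),\qquad J:=\operatorname{div}\pi .$$
*The **dominant energy condition (DEC)** is $\mu\ge|J|$.*

**Definition 2.** *An **asymptotically flat end** is a closed subset $\mathcal E\subset M$, identified by a diffeomorphism with $\{x\in\mathbb R^n: r=|x|\ge r_*\}$, on which*
$$g-\delta=o_2(r^{-q}),\qquad h=o_1(r^{-q-1}),\tag{1}$$
*and for which*
$$E(r):=\frac1{2c_n}\oint_{|x|=r}(\partial_jg_{ij}-\partial_ig_{jj})\nu_i,\qquad P_i(r):=\frac1{c_n}\oint_{|x|=r}\pi_{ij}\nu_j$$
*have finite limits $E$, $P$ as $r\to\infty$. A subset of $M$ is **$\mathcal E$-compact** if it lies in the union of $\mathcal E$ and a compact set.*

We do not assume that $\mu$ and $J$ are integrable.

**Definition 3.** *A **pp-wave** is $\mathbb R^{n+1}$ with a metric*
$$2\,du\,dv+F(u,z)\,du^2+|dz|^2,\qquad z\in\mathbb R^{n-1},\quad \Delta_zF\le0 .$$
*A **slice** of it is a spacelike graph $v=\varphi(u,z)$ over $\mathbb R^n$, with its induced metric and second fundamental form.*

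### 1.2 The Inequality and its Equality Case

**Theorem 1 (Positive Mass Theorem with Arbitrary Ends).** *Let $(M^n,g,h)$, $n\ge3$, be a complete initial data set which satisfies the DEC. Then every asymptotically flat end of $M$ has*
$$E\ge|P| .$$

**Theorem 2 (Equality Case).** *In Theorem 1, suppose that $g$ and $h$ are smooth. Then $E=|P|$ if and only if $(M,g,h)$ is a slice of a pp-wave. Moreover, $E=0$ if and only if it is a slice of Minkowski space. In particular, $E>|P|$ unless $M$ is diffeomorphic to $\mathbb R^n$.*

Smoothness is a local assumption here. No decay beyond (1) is required.

Theorem 1 follows at once from a localized statement. For spin manifolds such a statement is proved in [CLZ].

**Theorem 3 (Non-Existence of Long Extensions).** *Let $(\mathcal E,g,h)$ be an asymptotically flat end with $E<|P|$. There is a number $D$, depending only on this end, with the following property. In any initial data set having $\mathcal E$ as an end, the set $\{\operatorname{dist}(\cdot,\mathcal E)\le D\}$ either is not $\mathcal E$-compact or contains a point where the DEC fails.*

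In (1) one cannot replace $o$ by $O$, cf. [Ch]. Take a complete spacelike graph $t=t(r)$ in Minkowski space with $t'=r^{-q}$ for large $r$. It is vacuum and has $g=\delta-r^{2-n}dr^2$ near infinity, so $E=-\frac12$ and $P=0$. The pp-waves in Theorem 2 cannot be omitted either, since there are non-flat examples for $n\ge5$ [HL2], [HZ].

We quote the positive mass theorem only in the following special case.

**Positive Energy Theorem.** *Let $(M,g,h)$ be a smooth initial data set which satisfies the DEC, and suppose $M$ is $\mathcal E$-compact. If $h=0$ near infinity, and $g-\delta=O_j(r^{2-n})$ and $S=O_j(r^{-n-1})$ for all $j$, then $E\ge0$.*

For $n\le7$ this is contained in [EHLS]. For all $n$ it is contained in [HKLZ], Th. 1.2, and in [T], Th. 1.3; see also [L] and [BW2].

### 1.3 Outline of the Proofs

**Tilting.** If $E<|P|$, then $E<P\cdot w$ for some vector $w$ with $|w|<1$. We cut the data off to Euclidean data in a large annulus. The DEC is lost there, but $\mu-J(w)$ has positive integral. This is the quantity which enters the Schoen–Yau identity for a Jang graph with slope $w/\sqrt{1-|w|^2}$.

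**Shielding.** The shields of [LUY] can be realized by adding a multiple of $g$ to $h$, as in [LLU] and [T]. This produces a cross term with $\operatorname{tr}h$, which is the source of the sign condition in [T]. We first pass to the Jang graph, where $h$ has disappeared, and shield afterwards. The idea of shielding a regularized Jang graph at a fixed value of the regularization parameter is taken from [BW2]. We turn the shield into a new second fundamental form on a one-ended manifold, and this contradicts the Positive Energy Theorem.

**Killing Fields.** If $E=P\cdot w$ with $|w|=1$, the data minimize $E-P\cdot w$. Following Bartnik [B] and [HL1], [HL2], we look for a Lagrange multiplier. We obtain it from the Hahn–Banach theorem for a sublinear functional, which needs no Fredholm theory on the other ends. The multiplier is a causal Killing field $K$.

**Wave Fronts.** The degenerate elliptic equation for the length of $K$, and its relevance to pp-waves, were found in [HH]. We use this equation through a logarithmic energy estimate on $\mathcal E$ alone. The other ends enter only through a Liouville theorem on the wave fronts, for which completeness suffices.

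## 2 Tilted Jang Graphs

In this chapter we prove Theorem 3.

### 2.1 Basic Tools

**A. An Obstruction.** We first put the Positive Energy Theorem into a form suited to Jang graphs.

**Proposition 2.1.** *Let $(M',\gamma)$ be a smooth connected manifold which, outside a compact set, is the complement of a compact set in Euclidean space. Let $\Xi$ be a smooth 1-form and $\eta$ a smooth function, both compactly supported, and put*
$$U:=S(\gamma)+2\operatorname{div}\Xi-2|\Xi|^2+\eta^2-2|d\eta| .$$
*Let $v_A$ denote the mean value of $v$ over a fixed bounded open set $A\neq\emptyset$. Then there is no $\kappa>0$ such that*
$$\int_{M'}|dv|^2+Uv^2\ge\kappa\,v_A^2\tag{2}$$
*for all smooth $v$ which are constant near infinity.*

**Proof.** Assume (2) and put $V_0:=S(\gamma)+\eta^2-2|d\eta|$. Integration by parts gives $\int(2|\Xi|^2-2\operatorname{div}\Xi)v^2\ge-2\int|dv|^2$. Hence
$$\int4|dv|^2+V_0v^2\ge\int|dv|^2+\kappa v_A^2 .$$
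By the Poincaré inequality, the right side controls the $L^2$-norm of $v$ on any compact set. We can therefore choose a smooth compactly supported $V\le V_0$, so close to $V_0$ that
$$Q(v):=\int4|dv|^2+Vv^2\ge\tfrac12\Big(\int|dv|^2+\kappa v_A^2\Big).$$

We minimize $Q$ among all $v$ with $dv\in L^2$ and $v-1\in L^{2n/(n-2)}$. Passing to $|v|$ and using the strong maximum principle, we get a smooth minimizer $v>0$ with $4\Delta v=Vv$. Near infinity $v$ is harmonic, so $v=1+\alpha r^{2-n}+O(r^{1-n})$. Since
$$0<Q(v)=-4(n-2)\operatorname{Vol}(S^{n-1})\,\alpha,$$
we have $\alpha<0$.

Write $v=e^{(n-1)t/2}$ and define
$$\hat g:=e^{2t}\gamma,\qquad \hat h:=\frac{\eta e^{-t}}{n-1}\,\hat g .$$
Then $\hat J=-d(\eta e^{-t})$. Using $2|\eta||dt|\le(n-1)|dt|^2+\eta^2/(n-1)$ we get
$$2e^{2t}(\hat\mu-|\hat J|)=S(\gamma)-\frac{4\Delta v}{v}+(n-1)|dt|^2+\frac n{n-1}\eta^2-2|d\eta-\eta\,dt|\ \ge\ V_0-V\ \ge\ 0 .$$
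Near infinity, $\hat h=0$ and $S(\hat g)=O_j(r^{2-2n})$. The energy of $\hat g$ is $\frac{2(n-2)}{n-1}\alpha<0$. This contradicts the Positive Energy Theorem. $\square$

**B. Jang's Equation.** For smooth data $(g,h)$ and a function $f$ we put
$$W:=(1+|df|^2)^{1/2},\qquad\gamma:=g+df\otimes df,$$
$$\mathcal J(f):=\gamma^{ij}\big(W^{-1}\nabla_i\nabla_jf-h_{ij}\big),\qquad\Xi:=d\log W-W^{-1}h(\nabla f,\cdot).$$
In coordinates we abbreviate
$$[g,h]:=|g-\delta|+r|\partial g|+r^2|\partial^2g|+r|h|+r^2|\partial h| .$$
We use three standard facts.

**(J1)** *The Schoen–Yau identity* ([SY]; in this form [BW2], Appendix). For any $f$, with $\Theta:=\mathcal J(f)$,
$$\tfrac12S(\gamma)+\operatorname{div}_\gamma\Xi-|\Xi|^2_\gamma=\mathcal R+\tfrac12\Theta^2+\tfrac12\big|W^{-1}\nabla^2f-h\big|^2_\gamma,$$
$$\mathcal R:=\mu-W^{-1}J(\nabla f)+W^{-1}\langle df,d\Theta\rangle_g+\Theta\operatorname{tr}_\gamma h .$$

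**(J2)** *Existence* ([E], §2; see also [AEM], Th. 3.1). Let $\Omega$ be compact, with strictly mean convex boundary near which $h=0$. Given smooth boundary values, the equation $\mathcal J(f)=\tau f$ has a smooth solution on $\Omega$ for every sufficiently small $\tau>0$.

**(J3)** *Interior gradient estimate* ([BW2], Prop. A.1, after Korevaar–Simon and [E]). Let $\mathcal J(f)=\tau f$ on a coordinate ball of radius $s$, with $0<\tau\le s^{-2}$ and $|f|\le Cs$. Suppose that $|g-\delta|+s|\partial g|+s^2|\partial^2g|+s|h|+s^2|\partial h|$ is at most a small dimensional constant. Then $|df|$ is bounded at the center in terms of $n$ and $C$.

**C. Barriers.** Fix $w\in\mathbb R^n$ with $|w|<1$ and put
$$W_0:=(1-|w|^2)^{-1/2},\qquad a:=W_0w,\qquad\ell:=a\cdot x,\qquad\rho:=(r^2+\ell^2)^{1/2}.$$
Thus $r\le\rho\le W_0r$. In the rest of this chapter, the positive constants $c,c_0,c_1,C$ depend only on $n$ and $w$.

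**Lemma 2.2.** *There is $c_1\in(0,1)$ with the following property. For every $\epsilon\in(0,1)$ and all large $r_0$ there is a smooth function $k>0$ on $(r_0,\infty)$ such that:*

1. *$k\to\infty$ as $\rho\downarrow r_0$, and $k$ is integrable near $r_0$.*
2. *$k=\epsilon\rho^{-q}$ for large $\rho$.*
3. *If $b'=-k$ and $[g,h]\le c_1\epsilon r^{-q}$ on $\{\rho\ge r_0\}$, then*
$$\pm\mathcal J\big(\ell\pm b(\rho)\big)\le-c_1\epsilon\rho^{-q-1}\quad\text{on }\{\rho>r_0\}.$$

**Proof.** The lower sign follows from the upper one on replacing $(a,h)$ by $(-a,-h)$. We start with Euclidean data and $f=\ell+b(\rho)$. With $\kappa:=-\rho k'/k$,
$$W\mathcal J(f)=\frac k\rho(\kappa\alpha-\beta),\qquad\alpha:=\gamma^{ij}\rho_i\rho_j,\qquad\beta:=\rho\,\gamma^{ij}\rho_{ij}.$$
Since $df=a-k\,d\rho$, the quantity $W$ is comparable to $1+k$, and
$$\alpha=W^{-2}\big(|d\rho|^2+|a\wedge d\rho|^2\big)\le C/(1+k^2).$$
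The matrix $\rho\rho_{ij}=\delta_{ij}+a_ia_j-\rho_i\rho_j$ is nonnegative and has $n-1$ eigenvalues $\ge1$. The matrix $\gamma^{ij}$ dominates the orthogonal projection onto a hyperplane. Hence $\beta\ge n-2\ge1$. For $k=0$ we have $\alpha=1$ and $\beta=n-1$.

It follows that there are $c_0,k_0>0$ such that $\kappa\alpha-\beta\le-\frac14$ whenever
$$0\le\kappa\le c_0(1+k^2),\qquad\text{or}\qquad k\le k_0\ \text{ and }\ 0\le\kappa\le n-\tfrac32 .\tag{3}$$

Take $r_0$ with $r_0^{-q}<\min\{1,k_0\}/4$. We start from $k=\infty$ at $r_0$ with $\kappa=c_0(1+k^2)$, so that $k$ behaves like $(\rho-r_0)^{-1/2}$. Once $k<k_0$, we change $\kappa$ to $n-\frac32$, which exceeds $q$. Later we lower it to $q$, in such a way that $k$ merges with $\epsilon\rho^{-q}$. This gives a function $k\ge\epsilon\rho^{-q}$ with properties 1, 2 and (3).

For Euclidean data we now have
$$\mathcal J(f)\le-\frac{c\,k}{(1+k)\rho},\qquad|\mathrm{II}|\le\frac{C\,k}{(1+k)\rho},$$
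where $\mathrm{II}$ is the second fundamental form of the graph. The operator $\mathcal J(f)$ is the mean curvature of the graph in the product with $\mathbb R$, minus the tangential trace of $h$. Passing to $(g,h)$ therefore changes it by at most $C(|g-\delta||\mathrm{II}|+|\partial g|+|h|)$, whatever the slope. As $k/(1+k)\ge\frac12\epsilon\rho^{-q}$, property 3 follows for small $c_1$. $\square$

### 2.2 $E<|P|$ versus Long Extensions

**Proof of Theorem 3.** Choose $w$ with $|w|<1$ and $\mathfrak d:=c_n(P\cdot w-E)>0$. Fix a smooth cut-off function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[\frac32,\infty)$. Put $\chi_\lambda:=\chi(r/\lambda)$, extended by $1$ outside $\mathcal E$.

We choose, in this order:

- a small $\epsilon$, depending on $n$, $w$ and $\mathfrak d$;
- a large $r_0$, as in Lemma 2.2, so that for every $\lambda$ the data $(\delta+\chi_\lambda(g-\delta),\chi_\lambda h)$ satisfy $[\,\cdot\,,\cdot\,]\le\frac12c_1\epsilon r^{-q}$ on $\{\rho\ge r_0\}$, which is possible by (1);
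- a large $\lambda$, so that in particular $k=\epsilon\rho^{-q}$ for $\rho\ge\lambda/4$ and $c_n(P(\lambda)\cdot w-E(\lambda))>\frac34\mathfrak d$;
- $L:=\lambda^n/\epsilon^2$ and $D:=2L+2$.

These choices depend only on the end. Suppose that $\{\operatorname{dist}(\cdot,\mathcal E)\le D\}$ is $\mathcal E$-compact and satisfies the DEC.

**Closing Up.** Choose a connected $\mathcal E$-compact smooth domain which contains this set in its interior. If the domain has a boundary, we double it and close the second copy of $\mathcal E$ by a ball. We extend $(g,h)$ arbitrarily over the new part and obtain an $\mathcal E$-compact manifold $M'$.

Let $\sigma_0\ge0$ be a smooth function on $M'$ which vanishes for $r\ge\lambda$ and satisfies $|d\sigma_0|<1$ and $|\sigma_0-\frac12\operatorname{dist}(\cdot,\mathcal E)|\le1$. The DEC holds where $\sigma_0<L$. Put
$$M_\lambda:=M'\setminus\{r>\lambda\},\qquad A:=\{\lambda<r<4\lambda\}.$$

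On $\mathcal E$ we replace the data by the cut-off data above. Then we approximate in $C^2\times C^1$ by smooth data which are Euclidean for $r\ge2\lambda$. We again write $(g,h)$ for the result. For a close enough approximation we have $|d\sigma_0|\le1$ and
$$[g,h]\le c_1\epsilon r^{-q}\ \text{ on }\{\rho\ge r_0\},\qquad c_n\big(P(\lambda)\cdot w-E(\lambda)\big)\ge\tfrac34\mathfrak d,\tag{4}$$
$$\mu-|J|\ge-L^{-2}\ \text{ on }M_\lambda\cap\{\sigma_0<L\}.\tag{5}$$

**The Graph.** Let $\rho_1:=5W_0\lambda$. By (J2), we can solve $\mathcal J(f)=\tau f$ on $M'\setminus\{\rho>\rho_1\}$ with $f=\ell$ on the ellipsoid $\{\rho=\rho_1\}$. Here $\tau>0$ is small in terms of all previous choices.

We claim that
$$|f-\ell|\le b(\rho):=\int_\rho^{\rho_1}k\qquad\text{on }\{r_0\le\rho\le\rho_1\}.$$
A positive maximum of $f-\ell-b$ cannot lie on $\{\rho=\rho_1\}$. It cannot lie on $\{\rho=r_0\}$ either, because $b'=-\infty$ there. At an interior positive maximum we would have $f>\ell\ge-C\lambda$, and hence
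$$-C\tau\lambda\le\tau f=\mathcal J(f)\le\mathcal J(\ell+b)\le-c_1\epsilon\rho_1^{-q-1}.$$
This is false for small $\tau$. The lower bound is symmetric.

Thus $|f-\ell|\le C\epsilon\lambda^{1-q}$ on $\{\lambda/4\le r\le5\lambda\}$. By (J3), $|df|\le C$ on $\{\lambda/2\le r\le9\lambda/2\}$. On a slightly smaller annulus, [GT], Th. 13.6, gives a scale invariant Hölder bound for $df$. There $f-\ell$ solves a uniformly elliptic linear equation with Hölder coefficients,
$$\gamma^{ij}\partial_i\partial_j(f-\ell)=\gamma^{ij}\big(\Gamma^m_{ij}\partial_mf+Wh_{ij}\big)+\tau Wf=O(\epsilon\lambda^{-q-1}).$$
Linear interior estimates yield
$$|\partial^j(f-\ell)|\le C\epsilon\lambda^{1-q-j}.\tag{6}$$
This holds for $j\le1$ on $A$. It holds for $j\le3$ on $\{3\lambda\le r\le4\lambda\}$, where the data are Euclidean.

Now we cut off $f-\ell$ in $\{3\lambda\le r\le4\lambda\}$, so that $f=\ell$ for $r\ge4\lambda$. The estimates (6) persist. The metric $\gamma=g+df\otimes df$ is defined on all of $M'$. For $r\ge4\lambda$ it has constant coefficients, and $\Xi=0$. The function $\Theta=\mathcal J(f)$ equals $\tau f$ for $r\le3\lambda$ and vanishes for $r\ge4\lambda$. On $A$ it satisfies $|\Theta|+\lambda|d\Theta|\le C\epsilon\lambda^{-q-1}$.

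**The Annulus.** On $A$ we have
$$W^{-1}\nabla f=w+O(\epsilon\lambda^{-q}),\qquad d\mathrm{vol}_\gamma=\big(W_0+O(\epsilon\lambda^{-q})\big)dx .$$
Since $2q+2=n$, linearization gives
$$2\mathcal R=\partial_i\big(\partial_jg_{ij}-\partial_ig_{jj}-2\pi_{ij}w_j+2\Theta w_i\big)+O(\epsilon^2\lambda^{-n}).$$
We apply the divergence theorem. The outer boundary contributes nothing, and on the inner boundary $\Theta=\tau f$ is negligible for small $\tau$. With (4) we obtain
$$|\mathcal R|\le C\epsilon\lambda^{-q-2}\ \text{ on }A,\qquad\int_A2\mathcal R\,d\mathrm{vol}_\gamma\ge\tfrac32\mathfrak d-C\epsilon^2 .\tag{7}$$

**The Shield.** Put $\sigma:=\sigma_0+(1+f^2)^{1/2}$. Then $|d\sigma|_\gamma\le2$, and $\sigma\le C\lambda\le L/2$ on $A$. For large $T$, choose a smooth nondecreasing function $\theta$ with
$$\theta(s)=\frac8{L-s}\ \text{ on }[0,L/2],\qquad\theta'\le\frac{\theta^2}8,\qquad\theta=T\ \text{ on }[L,\infty).$$
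It is obtained by smoothing the reciprocal function $\max\{(L-s)/8,\,1/T\}$.

Let $\eta:=\chi_\lambda\,\theta(\sigma)$, and let $U$ be the function of Proposition 2.1 for $(\gamma,\Xi,\eta)$. By (J1),
$$U\ge2\mathcal R+\eta^2-2|d\eta|_\gamma .$$
We consider four regions.

- On $M_\lambda\cap\{\sigma<L\}$ we have $\eta^2-2|d\eta|\ge\frac12\eta^2\ge32L^{-2}$. Also $|f|<L$ and $\langle df,d\Theta\rangle\ge0$. So (5) gives $\mathcal R\ge-L^{-2}-n\tau L\sup|h|$, and $U\ge0$ for small $\tau$.
- On the compact set $M_\lambda\cap\{\sigma\ge L\}$ we have $\eta=T$ and $d\eta=0$. We choose $T$ last, so large that $U\ge0$ there.
- For $r\ge4\lambda$ we have $U=0$.
- On $A$ we have $|d\eta|\le C/L=C\epsilon^2\lambda^{-n}$. By (7), the function $U_0:=2\mathcal R-2|d\eta|\le U$ satisfies $|U_0|\le C\epsilon\lambda^{-q-2}$ and, for small $\epsilon$, $\int_AU_0\ge\mathfrak d$.

On $A$ the metric $\gamma$ is uniformly equivalent to $\delta$. Hence $\|v-v_A\|\le C\lambda\|dv\|$ and $\|U_0\|\le C\epsilon/\lambda$, with norms in $L^2(A)$. For small $\epsilon$ it follows that
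$$\int_AU_0v^2\ge\mathfrak d\,v_A^2-C\epsilon|v_A|\,\|dv\|-C\epsilon\|dv\|^2\ge\tfrac12\mathfrak d\,v_A^2-\|dv\|^2 .$$
Thus (2) holds with $\kappa=\mathfrak d/2$, which contradicts Proposition 2.1. $\square$

In a complete manifold the set $\{\operatorname{dist}(\cdot,\mathcal E)\le D\}$ is $\mathcal E$-compact for every $D$. So Theorem 1 is proved as well.

## 3 Causal Killing Fields

From now until the end of Ch. 4.2, $(M,g,h)$ is smooth and complete, satisfies the DEC, and has an end $\mathcal E$ with $E=|P|$. We fix a unit vector $w$ with $E=P\cdot w$, and rotate the coordinates so that $w=-\partial_1$.

### 3.1 Restoring the Energy Condition

For $\tilde g=u^{4/(n-2)}g$ and $\tilde h=u^{2/(n-2)}h$, the conformal transformation laws give
$$u^{\frac4{n-2}}\big(\tilde\mu-|\tilde J|_{\tilde g}\big)\ge\mu-|J|-\tfrac{2(n-1)}{n-2}\,u^{-1}\big(\Delta u+|h||du|\big).\tag{8}$$
Deformations of this kind are used in [L] and [J]. We need a conformal factor which stays bounded, however fast $h$ grows in the other ends.

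**Lemma 3.1.** *There are smooth functions $v\colon M\to[0,1]$ and $\omega>0$ with*
$$\Delta v+|h||dv|\le-\omega .$$
*On $\mathcal E$ they satisfy $v=O_2(r^{2-n})$, $\Delta v=O(r^{-n-1/4})$ and $\omega\ge c\,r^{-n-1/4}$ for some $c>0$.*

**Proof.** Fix a smooth $\omega_0>0$ which equals $r^{-n-1/4}$ on $\mathcal E$. Let $\mathcal C\supset\mathcal E$ be closed and $\mathcal E$-compact. Let $\Omega$ be a connected $\mathcal E$-compact smooth domain containing $\mathcal C$ in its interior. We solve
$$\Delta\sigma=-\omega_0\ \text{ on }\Omega,\qquad\sigma=T\ \text{ on }\partial\Omega,\qquad\sigma\to0\ \text{ at infinity}.$$
The barrier $r^{2-n}-r^{2-n-1/4}$ and Schauder estimates give $0<\sigma=O_2(r^{2-n})$.

The harmonic measure of $\partial\Omega$ has supremum less than $1$ on $\mathcal C$. So for large $T$ there is $T'$ with $\sup_{\mathcal C}\sigma<T'<T$. If $\partial\Omega=\emptyset$, take any $T'>\sup\sigma$.

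Near infinity, $|h||d\sigma|=O(r^{-n-q})$, and $q\ge\frac12$. Hence, for a large constant $\beta$,
$$|h||d\sigma|\le\tfrac12\omega_0+\beta|d\sigma|^2\quad\text{on }\Omega .$$
Define $\Psi$ by $\Psi(0)=0$, $\Psi'(s)=\exp(-\beta s-1/(T'-s))$ for $s<T'$, and $\Psi'(s)=0$ for $s\ge T'$. Then $\Psi''\le-\beta\Psi'$. The function $v_{\mathcal C}:=\Psi(\sigma)$ extends by a constant to all of $M$, and
$$\Delta v_{\mathcal C}+|h||dv_{\mathcal C}|\le-\tfrac12\Psi'(\sigma)\,\omega_0 .$$
Here $\Psi'(\sigma)$, extended by zero, has a positive lower bound on $\mathcal C$.

The left side is subadditive. We let $\mathcal C$ run through an exhaustion of $M$ and sum the functions $v_{\mathcal C}$ with rapidly decreasing positive coefficients. $\square$

### 3.2 The Multiplier and its Development

Let $\mathcal D$ be the space of smooth variations $(\dot g,\dot h)$ with $\mathcal E$-compact support which, near infinity, have the form
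$$\dot g=\alpha r^{2-n}\delta,\qquad\dot h_{ij}-\dot h_{mm}\delta_{ij}=\partial_iY_j+\partial_jY_i-\partial_mY_m\,\delta_{ij},\qquad Y=b\,r^{2-n},$$
with $\alpha\in\mathbb R$ and $b\in\mathbb R^n$. Then $\dot E=\frac{n-2}2\alpha$ and $\dot P=-\frac{n-2}{n-1}b$ take arbitrary values.

As in Corvino–Huang [CH], we modify the linearized constraint map to account for the dependence of $|J|_g$ on $g$:
$$\mathcal L(\dot g,\dot h):=\big(\dot\mu,\ \dot J-\tfrac12\dot g(J^\sharp,\cdot)\big).$$
The model variations solve the Euclidean linearized constraints. Hence $\mathcal L(\dot g,\dot h)=O(r^{-n-q})$ on $\mathcal E$.

**Proposition 3.2.** *There are a smooth function $N>0$ and a smooth vector field $X$ on $M$ with*
$$N\ge|X|,\qquad\mathcal L^*(N,X)=0,\qquad N\mu+J(X)=0,\qquad(N,X)=(1,\partial_1)+o_2(r^{-q}).$$

**Proof.** Let $\mathcal Y$ be the space of continuous sections $\Phi=(\Phi_0,\Phi_1)$ of $\mathbb R\oplus T^*M$ with $\mathcal E$-compact support and with $|\Phi|=o(\omega)$ at infinity of $\mathcal E$. The functional
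$$p(\Phi):=\sup_M\ \omega^{-1}\big(|\Phi_1|-\Phi_0\big)^+$$
is finite and sublinear on $\mathcal Y$.

**A Variational Inequality.** Let $(\dot g,\dot h)\in\mathcal D$, $\beta\in C_c^\infty(M)$ and $\Phi:=\mathcal L(\dot g,\dot h)+\beta\,(\mu,J)$. We claim that
$$\dot E-\dot P\cdot w\ge-C\,p(\Phi),\tag{9}$$
with $C$ independent of $\dot g$, $\dot h$ and $\beta$.

Put $(g_t,h_t):=(g+t\dot g,h+t\dot h)$ for small $t>0$. We have
$$(\mu,J)+t\mathcal L(\dot g,\dot h)=(1-t\beta)(\mu,J)+t\Phi .$$
The second order errors have $\mathcal E$-compact support and are $O(t^2r^{2-2n})$ on $\mathcal E$. So there is a constant $C'$, depending on the variation, with
$$\mu_t-|J_t|_{g_t}\ge-\big(t\,p(\Phi)+C't^2\big)\,\omega .$$
For small $t$, the inequality of Lemma 3.1 holds for $(g_t,h_t)$ with $\omega/2$ in place of $\omega$. By (8), the conformal factor
$$u=1+sv,\qquad s:=2\big(t\,p(\Phi)+C't^2\big),$$
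restores the DEC on all of $M$.

The new data are complete. Since $\Delta v$ is integrable on $\mathcal E$, the flux of $v$ converges, and $\mathcal E$ remains asymptotically flat. The new value of $E-P\cdot w$ is $t(\dot E-\dot P\cdot w)+C''s$, where $C''$ depends only on this flux. It is nonnegative by Theorem 1. Dividing by $t$ and letting $t\to0$ proves (9).

**The Multiplier.** By (9), the rule $\Phi\mapsto\dot E-\dot P\cdot w$ is a well defined linear functional on a subspace of $\mathcal Y$. The Hahn–Banach theorem extends it to a linear functional $\Lambda\ge-Cp$ on $\mathcal Y$.

Then $\Lambda$ is bounded for the norm $\sup|\Phi|/\omega$, for which compactly supported sections are dense. It is nonnegative when $\Phi_0\ge|\Phi_1|$. By the Riesz theorem there are Radon measures $N\ge|X|$ with
$$c_n\Lambda(\Phi)=\int N\Phi_0+\Phi_1(X)\qquad\text{for all }\Phi\in\mathcal Y .$$
Compactly supported variations give $\mathcal L^*(N,X)=0$ and $N\mu+J(X)=0$.

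The $\dot h$-component of $\mathcal L^*(N,X)=0$ is
$$L_Xg=-2Nh .\tag{10}$$
The $\dot g$-component prescribes $\nabla^2N-(\Delta N)g$, and hence $\nabla^2N$. Differentiating (10) as for Killing fields, we find that $Z:=(N,X)$ solves a system of the form
$$\nabla^2Z=(\mathrm{Rm}+\nabla h+h*h)*Z+h*\nabla Z .\tag{11}$$
Its trace is elliptic, so $Z$ is smooth. If $N$ vanished at a point, then $N\ge|X|$ would force the 1-jet of $Z$ to vanish there. By (11) we would get $Z\equiv0$, whereas $\Lambda\ne0$. So $N>0$.

**Asymptotics** (cf. [BeC]). On $\mathcal E$, (11) gives
$$|\partial^2Z|\le o(r^{-q-1})\big(|\partial Z|+|Z|/r\big).$$
Gronwall's inequality along rays shows that $\partial Z$ is bounded. Then $\partial^2Z=O(r^{-q-1})$, so $\partial Z$ has a limit at infinity. This limit is zero, because $N\ge|X|$ excludes a nonzero linear leading term.

If $\partial Z=O(r^{-s})$ with $0\le s<1$, integration from infinity improves this to $O(r^{-s-q})$. After finitely many steps $Z$ is bounded, and one further step gives $Z=(N_\infty,X_\infty)+o_2(r^{-q})$.

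Finally, integration by parts for a general $(\dot g,\dot h)\in\mathcal D$ gives
$$\Lambda\big(\mathcal L(\dot g,\dot h)\big)=N_\infty\dot E+X_\infty\cdot\dot P .$$
Hence $(N_\infty,X_\infty)=(1,-w)=(1,\partial_1)$. $\square$

We now pass to the Killing development $\mathbb R\times M$, with the metric
$$\mathbf g:=-\psi\,dt^2+2X^\flat dt+g,\qquad\psi:=N^2-|X|^2\ge0 .$$
Its Killing field is $K:=\partial_t=N\mathbf n+X$, where $\mathbf n$ is the unit normal of $M=\{t=0\}$. By (10), $M$ has second fundamental form $h$. The following fact goes back to [HL2].

**Lemma 3.3.** *We have $\mu\psi=0$ and $\mathbf{Ric}=\mu N^{-2}K^\flat\otimes K^\flat$. In particular, $\mathbf{Ric}(K,\cdot)=0$.*

**Proof.** We have $N\mu+J(X)=0$, $\mu\ge|J|$ and $N\ge|X|$. This forces $J=-\mu X^\flat/N$ and $\mu\psi=0$.

Keep $N$ and $X$ fixed, and consider $I(g,h):=\int(N\mu+J(X))\,d\mathrm{vol}_g$ under compactly supported variations. At $h=-L_Xg/2N$ it is stationary in $h$. There it agrees, up to divergences, with the Einstein–Hilbert action $\frac12\int S(\mathbf g)N\,d\mathrm{vol}_g$. Its derivative in the direction $\dot g$ is therefore $-\frac12\int N\langle\mathbf G|_{TM},\dot g\rangle$, where $\mathbf G$ is the Einstein tensor.

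By Proposition 3.2 the same derivative equals $\frac12\int\dot g(J^\sharp,X)$. Hence $\mathbf G|_{TM}=\mu N^{-2}X^\flat\otimes X^\flat$. The Gauss and Codazzi equations give $\mathbf G(\mathbf n,\mathbf n)=\mu$ and $\mathbf G(\mathbf n,\cdot)|_{TM}=J$. So $\mathbf G=\mu N^{-2}K^\flat\otimes K^\flat$, and this tensor is trace free. $\square$

## 4 Wave Fronts

We show that $K$ is null and parallel, and we identify the development.

### 4.1 The Killing Field is Null near Infinity

By Lemma 3.3, the closed 2-form $\mathbf F:=dK^\flat$ is divergence free. Cartan's formula gives $i_K\mathbf F=d\psi$. Put
$$\mathsf E:=\mathbf F(\mathbf n,\cdot)|_{TM},\qquad\mathsf B:=\mathbf F|_{TM}=dX^\flat,\qquad\mathsf A:=g^{-1}-N^{-2}X\otimes X\ge0,$$
and let $|\mathsf B|^2=\sum_{i<j}\mathsf B_{ij}^2$ in an orthonormal frame. On $M$ we then have
$$\operatorname{div}\mathsf E=0,\qquad d\psi=N\mathsf E+i_X\mathsf B,\qquad\operatorname{div}(N\mathsf A\,d\psi)=N\big(|\mathsf E|^2-|\mathsf B|^2\big).\tag{12}$$
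The last equation is the identity $\Box\psi=-\frac12\mathbf F_{\alpha\beta}\mathbf F^{\alpha\beta}$, cf. [HH]. Since $2|\mathsf B(X,\mathsf E)|\le N(|\mathsf E|^2+|\mathsf B|^2)$, it implies
$$\operatorname{div}(N\mathsf A\,d\psi)\le2\langle\mathsf E,d\psi\rangle .\tag{13}$$

We write $|\cdot|_{\mathsf A}$ for the seminorm defined by $\mathsf A$. We call a vector $V$ *horizontal* if $V\perp X$. In that case $|V\xi|\le|V||d\xi|_{\mathsf A}$ for any function $\xi$. For $s>0$ we put
$$\xi_s:=\log(1+\psi/s).$$

**Lemma 4.1.** *On every compact subset of $M$, the integral of $|d\xi_s|^2_{\mathsf A}$ is bounded independently of $s$.*

**Proof.** By (12), $X\psi=N\mathsf E(X)$. Hence
$$\langle\mathsf E,d\psi\rangle=\mathsf A(\mathsf E,d\psi)+N^{-3}(X\psi)^2 .$$
As $\psi\ge0$ is smooth, we have $|d\psi|^2\le C\psi$ locally. So the right side of (13) is locally at most $C(|d\psi|_{\mathsf A}+\psi)$. We multiply by $\chi^2/(\psi+s)$, for a compactly supported cut-off function $\chi$, and integrate by parts. This gives
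$$\int\chi^2N|d\xi_s|^2_{\mathsf A}\le C\int\chi|d\xi_s|_{\mathsf A}+C .\qquad\square$$

On $\mathcal E$ we write $x=(x^1,y)$. Put $\varsigma:=|x^1|+|y|$ and $A_R:=\{R\le\varsigma\le2R\}$. In the rest of this section $R$ is large, and $C$ is independent of $R$, $s$ and $T$.

**Lemma 4.2.** *There are constants $C_R$, independent of $s$, with*
$$\int_{\varsigma\ge R}|d\xi_s|^2_{\mathsf A}\le C_R+CR^{-q-2}\int_{A_R}\xi_s .$$

**Proof.** We first show that the flux of $N\mathsf A\,d\psi$ through large spheres tends to zero. In the coordinates $(t,x)$ we have
$$(\mathsf A\,d\psi)^i=-\psi\,\mathbf F^{ti}+X_j\mathbf F^{ji}.$$
The antisymmetric matrix $\mathcal F^{ji}:=N\sqrt{\det g}\ \mathbf F^{ji}$ satisfies $\partial_j\mathcal F^{ji}=0$, because $\mathbf F$ is divergence free and independent of $t$. We also have $\mathbf F=o(r^{-q-1})$, $\psi=o(r^{-q})$ and $X_j=\delta_{1j}+o(r^{-q})$. Therefore
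$$N\sqrt{\det g}\,(\mathsf A\,d\psi)^i=\mathcal F^{1i}+o(r^{1-n})=\partial_j(x^1\mathcal F^{ji})+o(r^{1-n}).$$
The divergence of an antisymmetric matrix has zero flux through any sphere. This proves the assertion about the flux.

Let $\chi$ be a Lipschitz function supported in $\{\varsigma\ge R\}$, equal to $1$ on $\{\varsigma\ge2R\}$, with $|d\chi|\le C/R$. We multiply (13) by $\chi^2/(\psi+s)$ and integrate both sides by parts, using $\operatorname{div}\mathsf E=0$.

For fixed $s$ the boundary terms at infinity vanish. Indeed, $(\psi+s)^{-1}=s^{-1}+o(r^{-q})$, the flux above tends to zero, and $\xi_s\mathsf E=o(r^{1-n})$. We obtain
$$\int\chi^2N|d\xi_s|^2_{\mathsf A}\le\int N\mathsf A(d\xi_s,d\chi^2)-2\int\xi_s\langle\mathsf E,d\chi^2\rangle .$$
Lemma 4.1 bounds the first term on the right, and also the integral of $|d\xi_s|_{\mathsf A}^2$ over $A_R$. In the last term, $|\mathsf E||d\chi|\le CR^{-q-2}$. $\square$

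Next we prove a Hardy inequality which uses only horizontal derivatives. We do not yet know that $X^\perp$ is integrable. Put $\varrho:=(|y|^2+R^2)^{1/2}$.

**Lemma 4.3.** *Let $T\ge1$. Let $\xi$ be a Lipschitz function on $\{\varsigma\ge R\}$ with bounded support, vanishing where $\varrho\ge Re^T$. Then*
$$\int_{A_R}\xi^2\le CR^2T\int_{\varsigma\ge R}|d\xi|^2_{\mathsf A}.$$

**Proof.** Let $V$ be the orthogonal projection of $y^a\partial_a$ onto $X^\perp$. Then
$$|V-y^a\partial_a|\le r^{-q}|y|,\qquad\operatorname{div}V=n-1+O(r^{-q}).$$
In particular, $V\varsigma\ge0$ wherever $\varsigma$ is differentiable.

Put $\vartheta:=\log(\varrho/R)$ and $\zeta:=|y|^2/\varrho^2\in[0,1)$. Then $V\vartheta=\zeta+O(r^{-q})$, and $r^{-q}\le CR^{-q}e^{-q\vartheta}$ on $\{\varsigma\ge R\}$.

Let $b$ solve $b'=2b^2+e^{-q\vartheta}b$ on $[0,T]$ with $b(T)=1$. The equation for $1/b$ is linear, and it shows that $1/(CT)\le b\le1$. For the horizontal field $\mathcal V:=b(\vartheta)\varrho^{-2}V$ and large $R$ we compute
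$$\varrho^2\big(\operatorname{div}\mathcal V-|\mathcal V|^2\big)\ge2(1-\zeta)b+\zeta(b'-2b^2)-CR^{-q}e^{-q\vartheta}b\ge\tfrac12e^{-q\vartheta}b .$$
So $\operatorname{div}\mathcal V-|\mathcal V|^2$ is nonnegative, and on $A_R$ it is at least $1/(CR^2T)$.

Since $V\varsigma\ge0$, the divergence theorem gives $\int_{\varsigma\ge R}\operatorname{div}(\xi^2\mathcal V)\le0$. Hence
$$\int\xi^2\operatorname{div}\mathcal V\le2\int|\xi|\,|\mathcal V\xi|\le\int\xi^2|\mathcal V|^2+|d\xi|^2_{\mathsf A}.\qquad\square$$

**Proposition 4.4.** *The function $\psi$ vanishes near infinity in $\mathcal E$.*

**Proof.** For large $r$ we have $\psi\le r^{-q}$. So, for small $s$, the function $(\xi_s-1)^+$ vanishes for $r\ge s^{-1/q}$. Lemma 4.3 applies to it with $T=C\log(1/s)$. Together with Lemma 4.2 this gives
$$\int_{A_R}\big((\xi_s-1)^+\big)^2\le CR^2\log(1/s)\Big(C_R+R^{-q-2}\int_{A_R}\xi_s\Big).$$
As $s\to0$, the functions $\xi_s/\log(1/s)$ converge boundedly on $A_R$ to the indicator function of $\{\psi>0\}$. Let $m_R$ be the volume of $A_R\cap\{\psi>0\}$. Dividing by $\log^2(1/s)$ we get
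$$m_R\le CR^{-q}m_R .$$
Thus $m_R=0$ for all large $R$. $\square$

### 4.2 Flat Fronts Fill the Manifold

Let $\mathcal N$ be the interior of $\{\psi=0\}$.

**Proposition 4.5.** *On $\mathcal N$, the form $X^\flat$ is closed and nowhere zero, and $K$ is parallel on $\mathbb R\times\mathcal N$. The leaves of $X^\perp$ in $\mathcal N$ are complete and Ricci flat.*

**Proof.** On $\mathcal N$ we have $|X|=N>0$. By (12), $N\mathsf E=-i_X\mathsf B$ and $|\mathsf E|=|\mathsf B|$ there. Hence $\mathsf B=dX^\flat$ vanishes on $X^\perp$, and $X^\perp$ is integrable.

**Completeness.** Let $\Phi_t$ be the flow of a compactly supported horizontal vector field $V$, and let $B$ be a small ball in $\mathcal N$. Since $\xi_s=0$ on $B$, for $t>0$ we have
$$\int_B(\xi_s\circ\Phi_t)^2\le t\int_0^t\int_B|V\xi_s|^2\circ\Phi_{t'}\ dt' .$$
By Lemma 4.1 the right side stays bounded as $s\to0$. So $\psi=0$ on $\Phi_t(B)$. Thus such flows preserve $\mathcal N$.

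Put $\nu:=X/|X|$. A geodesic $c$ of a leaf solves
$$\nabla_{\dot c}\dot c=-\langle\nabla_{\dot c}\nu,\dot c\rangle\,\nu .$$
This equation makes sense wherever $X\neq0$, and it preserves horizontality. At a finite end of its parameter interval, $c$ converges in the complete manifold $M$ to a point where $|X|=N>0$. So $c$ continues as a smooth horizontal curve. A short arc of this curve is a flow line of a field $V$ as above, and it therefore stays in $\mathcal N$. Hence the leaves are complete.

**The Equations on a Leaf.** Locally we write $X^\flat=e^\phi du$, so that $\mathbf g=2e^\phi du\,dt+g$. Choose coordinates $(u,z)$, and let $\gamma$ be the metric of the leaf $\{u=0\}$. We pull $\mathbf g$ back under $(u,t)\mapsto(\epsilon u,t/\epsilon)$ and let $\epsilon\to0$. The metrics converge smoothly to the warped product
$$2e^{\phi(0,z)}du\,dt+\gamma .$$
By Lemma 3.3, $\mathbf{Ric}$ is a multiple of $du^2$, so its pull-back tends to zero. The warped product is therefore Ricci flat. On the leaf this means
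$$\operatorname{Ric}_\gamma=\nabla^2\phi+\tfrac12d\phi\otimes d\phi,\qquad\Delta\phi+|d\phi|^2=0 .\tag{14}$$
The restriction of $d\phi$ to the leaf is determined by $dX^\flat=d\phi\wedge X^\flat$. So $\phi$ is globally defined on the universal cover of the leaf.

**A Liouville Theorem.** On a complete manifold, (14) forces $d\phi=0$. This is a result of Case [Ca], and we recall the argument. For $\Delta_\phi:=\Delta+\nabla\phi\cdot\nabla$, Bochner's formula and (14) give
$$\Delta_\phi|d\phi|^2\ge|d\phi|^4 .$$
Since $\operatorname{Ric}-\nabla^2\phi-\frac12d\phi\otimes d\phi\ge0$, the distance $d$ from a point satisfies $\Delta_\phi d\le n/d$ in the barrier sense [Q]. The maximum principle on the ball of radius $R$ then gives
$$(1-d^2/R^2)^2|d\phi|^2\le C/R^2 .$$
Letting $R\to\infty$ we get $d\phi=0$.

Thus the leaves are Ricci flat and $\mathsf B=0$. Then $\mathsf E=0$ as well, and $\boldsymbol\nabla K^\flat=\frac12\mathbf F=0$. $\square$

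**Proposition 4.6.** *The data $(M,g,h)$ form a slice of a pp-wave, with $K=\partial_v$.*

**Proof. The Fronts through the End.** For large $R$, the simply connected set $\{r\ge R\}$ lies in $\mathcal N$ by Proposition 4.4. There $X^\flat=du$, with $du=dx^1+o(1)$.

For each $c\in\mathbb R$, the set $\Sigma_c^{\rm ext}:=\{u=c,\ |y|\ge R\}$ is thus a graph over $\{|y|\ge R\}$. Its slope is bounded uniformly in $c$, and its induced metric tends to the Euclidean metric at infinity. The leaf $\Sigma_c$ containing it is complete and Ricci flat, with asymptotic volume ratio at least $1$. By the Bishop–Gromov theorem, $\Sigma_c$ is isometric to $\mathbb R^{n-1}$.

The sphere $\partial\Sigma_c^{\rm ext}$ has diameter at most $CR$ in $\Sigma_c$, and $\Sigma_c^{\rm ext}$ is its unbounded side. So $\Sigma_c\setminus\Sigma_c^{\rm ext}$ has diameter at most $CR$, uniformly in $c$. It also follows that the leaves $\Sigma_c$ are pairwise distinct.

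**They Fill $M$.** The set $M_0:=\bigcup_c\Sigma_c$ is the union of all leaves meeting the open set $\{|y|>R\}$, so it is open. To see that it is closed, let $p_j\in\Sigma_{c_j}$ converge to $p\in M$. If infinitely many $p_j$ lie in $\{|y|\ge R\}$, so does $p$.

Otherwise, $p_j$ is the endpoint of a leaf geodesic of length at most $CR$ which starts on $\partial\Sigma_{c_j}^{\rm ext}$. The starting points stay bounded in $M$. So a subsequence of the initial vectors converges to a vector tangent to some $\Sigma_c$. The limiting geodesic exists for all time in $\mathcal N$, by Proposition 4.5, and it ends at $p$. Hence $p\in M_0$, and $M_0=M$.

**Coordinates.** Choose a smooth curve $c\mapsto p(c)\in\Sigma_c^{\rm ext}$ and orthonormal frames of the leaves along it. The exponential maps of the leaves give a smooth bijection $\mathbb R\times\mathbb R^{n-1}\to M$. The closed form $X^\flat$ pulls back to $dc$, so this map is a diffeomorphism. In the resulting coordinates $(u,z)$,
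$$\mathbf g=2\,du\,dt+|dz|^2+2Y_a\,dz^adu+H\,du^2,$$
with $Y_a$ and $H$ independent of $t$. Put $\beta_{ab}:=\partial_aY_b-\partial_bY_a$. Modulo $K$ we have $\boldsymbol\nabla_c\partial_b=0$ and $\boldsymbol\nabla_u\partial_b=\frac12\beta_{ba}\partial_a$. Therefore
$$\mathbf R(\partial_c,\partial_d)\partial_b\equiv0,\qquad\mathbf R(\partial_c,\partial_u)\partial_b\equiv\tfrac12\partial_c\beta_{ba}\,\partial_a\pmod K .$$

Lemma 3.3 gives $\mathbf{Ric}(\partial_u,\partial_b)=0$. So the closed 2-form $\beta$ is also coclosed on each leaf, and its components are harmonic.

The vector $\partial_u-N^{-2}X$ is tangent to the leaves. Hence $|\partial_z\beta|$ is bounded by a multiple of $N^{-1}|\mathbf R|_{TM}|$. By the Gauss equation and (1), this tends to zero at infinity of each leaf. The maximum principle gives $\partial_z\beta=0$, that is, $\beta=\beta(u)$.

A rotation $O(u)$ of the frames, determined by a linear ODE, makes $\beta=0$. Then $Y_a=\partial_a\varphi$ for a smooth function $\varphi(u,z)$. With $v:=t+\varphi$ we obtain
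$$\mathbf g=2\,du\,dv+F\,du^2+|dz|^2,\qquad M=\{v=\varphi\}.$$
Finally, $\mathbf{Ric}=-\frac12\Delta_zF\,du^2$, so $\Delta_zF\le0$ by Lemma 3.3. $\square$

### 4.3 The Energy-Momentum of a Slice

It remains to prove the converse under the weak decay (1).

**Proposition 4.7.** *Let a spacelike hypersurface of a pp-wave have an asymptotically flat end. Write $\pm\partial_v=N\mathbf n+X$ with $N>0$. Then $(N,X)$ has a limit at infinity, with $N_\infty=|X_\infty|>0$ and*
$$N_\infty E+X_\infty\cdot P=0 .$$

**Proof.** Since $\partial_v$ is null and parallel, we have $|X|=N$, $\nabla X=-Nh$ and $dN=-h(X,\cdot)$. So $\log N$ converges at infinity. After scaling and rotating, $(N,X)=(1,\partial_1)+o_1(r^{-q})$.

Put $m:=g-\delta$, and let $a,b$ run from $2$ to $n$. We insert $h_{ij}=\Gamma^1_{ij}-\partial_iX_j+o(r^{1-n})$ into the definition of $P_1$. The terms containing $X$ or $m_{1a}$ form divergences of antisymmetric matrices and have no flux. What remains is
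$$2c_n\big(E(r)+P_1(r)\big)=\int_{-r}^rdx^1\oint_{|y|^2=r^2-(x^1)^2}T_a\nu_a+o(1),\qquad T_a:=\partial_bm_{ab}-\partial_am_{bb}.$$

The leaves of $X^\perp$ are flat, their second fundamental form is $-h$, and their tangent planes are $o(r^{-q})$-close to those of $\{x^1=\text{const}\}$. By the Gauss equation, the linearized curvature tensor of $m_{ab}$ on these hyperplanes is $o(r^{-n})$.

Let $G$ be the corresponding linearized Einstein tensor. It is divergence free, with trace $-\frac{n-3}2\partial_aT_a$. Extending $m_{ab}$ inside a sphere $\{|y|=\text{const}\}$ and using the divergence theorem, we get
$$(n-3)\oint T_a\nu_a=-2\oint G(y,\nu).$$
For $n\ge4$ the inner integral above is therefore $o(r^{-1})$. For $n=3$ we have $T=o(r^{-3/2})$, and we get the same bound by integrating $\partial_aT_a=o(r^{-3})$ over the exterior of the circle. Hence $E+P_1=0$. $\square$

**Proof of Theorem 2.** If $E=|P|$, Proposition 4.6 shows that the data form a slice of a pp-wave. Conversely, for such a slice Proposition 4.7 gives $E\le|P|$, and Theorem 1 gives equality.

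Suppose $E=0$. Then $P=0$, and Ch. 3 applies to every unit vector $w$. For each $w$ we get a section $(N,X)$ of $\mathbb R\oplus TM$ with limit $(1,-w)$ which satisfies
$$\nabla X=-Nh,\qquad dN=-h(X,\cdot).$$
These sections are parallel for a connection which depends only on $(g,h)$, and they span the bundle. So this connection is flat.

In any one of the pp-waves obtained, this means $\mathbf R(V,V')=0$ for all $V,V'\in TM$. Since also $\mathbf R(K,\cdot)=0$, the pp-wave is flat. Then $F$ is affine in $z$. A substitution $z\mapsto z+c(u)$, combined with a change of $v$ which is affine in $z$, removes $F$. Thus the pp-wave is Minkowski space.

Finally, for a slice of Minkowski space, Proposition 4.7 applies to every null translation. The map from translations to their limits $(N_\infty,X_\infty)$ is linear and preserves the Lorentz product. So these limits span $\mathbb R^{n+1}$, and $E=0$, $P=0$. $\square$

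## References

[AEM] L. Andersson, M. Eichmair, J. Metzger, *Jang's equation and its applications to marginally trapped surfaces*, arXiv:1006.4601.

[B] R. Bartnik, *Phase space for the Einstein equations*, Comm. Anal. Geom. 13 (2005).

[BaC] R. Bartnik, P. Chruściel, *Boundary value problems for Dirac-type equations*, J. reine angew. Math. 579 (2005).

[BeC] R. Beig, P. Chruściel, *Killing vectors in asymptotically flat space-times I*, J. Math. Phys. 37 (1996).

[BW1] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.

[BW2] S. Brendle, Y. Wang, *On the spacetime positive energy theorem in arbitrary dimension*, arXiv:2604.18561.

[Ca] J. Case, *The nonexistence of quasi-Einstein metrics*, Pacific J. Math. 248 (2010).

[Ch] P. Chruściel, *A remark on the positive-energy theorem*, Class. Quantum Grav. 3 (1986).

[CH] J. Corvino, L.-H. Huang, *Localized deformation for initial data sets with the dominant energy condition*, Calc. Var. PDE 59 (2020).

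[CLZ] S. Cecchini, M. Lesourd, R. Zeidler, *Positive mass theorems for spin initial data sets with arbitrary ends and dominant energy shields*, arXiv:2307.05277.

[E] M. Eichmair, *The Plateau problem for marginally outer trapped surfaces*, J. Differential Geom. 83 (2009).

[EHLS] M. Eichmair, L.-H. Huang, D. Lee, R. Schoen, *The spacetime positive mass theorem in dimensions less than eight*, J. Eur. Math. Soc. 18 (2016).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.

[HH] S. Hirsch, L.-H. Huang, *Monotonicity of causal Killing vectors and geometry of ADM mass minimizers*, arXiv:2510.10306.

[HKLZ] S. Hirsch, M. Khuri, M. Lesourd, Y. Zhang, *The hyperboloidal and spacetime positive mass theorem in all dimensions*, arXiv:2604.24746.

[HL1] L.-H. Huang, D. Lee, *Equality in the spacetime positive mass theorem*, Comm. Math. Phys. 376 (2020).

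[HL2] L.-H. Huang, D. Lee, *Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar*, J. Differential Geom. 126 (2024).

[HZ] S. Hirsch, Y. Zhang, *Initial data sets with vanishing mass are contained in pp-wave spacetimes*, preprint, 2024.

[J] J. Jaracz, *Conformal deformations of initial data sets to the strict dominant energy condition using a spacetime Poisson equation*.

[L] J. Lohkamp, *The higher dimensional positive mass theorem II*, arXiv:1612.07505.

[LLU] D. Lee, M. Lesourd, R. Unger, *Density and positive mass theorems for incomplete manifolds*, Calc. Var. PDE 62 (2023).

[LUY] M. Lesourd, R. Unger, S.-T. Yau, *The positive mass theorem with arbitrary ends*, J. Differential Geom. 128 (2024).

[O] OpenAI, *The spacetime Penrose inequality and enclosing area*, preprint, 2026, github.com/openai/math.

[Q] Z. Qian, *Estimates for weighted volumes and applications*, Quart. J. Math. 48 (1997).

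[SY] R. Schoen, S.-T. Yau, *Proof of the positive mass theorem II*, Comm. Math. Phys. 79 (1981).

[T] T.-Y. Tsang, *Positive mass theorem for initial data sets with arbitrary ends*, arXiv:2604.26978.

[W] E. Witten, *A new proof of the positive energy theorem*, Comm. Math. Phys. 80 (1981).

[Z] J. Zhu, *Positive mass theorem with arbitrary ends and its application*, Int. Math. Res. Not. (2023).
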